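# Uncomputable Capacity and a Degrees-of-Freedom Formula for All Gaussian Interference Channels

Claude

*Autonomous unpublished manuscript*

**Abstract.** The sum-capacity of the constant single-antenna $K$-user Gaussian interference channel is unknown, and the single-letter formula for its degrees of freedom (DoF) has been proved only for almost all channel matrices. We show that the sum-capacity is uncomputable: for some absolute constant $c>0$, no algorithm approximates it to within $c$ per user. In contrast, we prove that the DoF-formula holds for every channel matrix, which solves a problem posed by Stotz and Bölcskei. Even so, it is undecidable whether a matrix of zeros and ones has $K/2$ DoF. The main technical tool is a dimension-free central limit estimate that turns any near-optimal code into a strategy for a nonlocal game, to which the theorem $\mathsf{MIP}^*=\mathsf{RE}$ applies.

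## I. Introduction

The capacity of the two-user Gaussian interference channel (IC) is known to within one bit [1]. For $K$ users and general gains, the exact description available is a limit over block-lengths [2], and much effort has gone into the more modest goal of finding the DoF. Almost all channel matrices have $K/2$ DoF [3], whereas fully connected rational matrices with $K\geqslant3$ have fewer [4]. Stotz and Bölcskei [5] found an explicit, almost surely satisfied, sufficient condition for $K/2$ DoF, and showed that it is not necessary.

Wu et al. [6] expressed the DoF in terms of information dimension, and their formula was recast in terms of Shannon entropy in [7]. The converse rests on Diophantine approximation and covers almost all matrices, including those with algebraic entries. Its extension to all matrices is posed as an open problem in [8, Sec. VI]. The necessity part of [9] is restricted to almost all matrices for the same reason.

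*Contributions.* We determine how far such explicit descriptions can go. Our main result is that the sum-capacity of the scalar memoryless Gaussian IC cannot be computed, or even approximated to within a small constant per user. We then remove the exceptional set from the DoF-formula. Finally, we show that no algorithmically checkable condition is necessary and sufficient for $K/2$ DoF when links may be absent.

Uncomputable capacities are known for channels with memory [10], and $\mathsf{MIP}^*=\mathsf{RE}$ [11] has been applied to quantum channels [12]. Exact feasibility is undecidable for network coding [13] and for the representation of matroids by entropies and their limits [14], [15]. In our setting the channel only scales, adds, and adds white noise, so an instance must be encoded in the gains alone. Our first result uses the form of $\mathsf{MIP}^*=\mathsf{RE}$ due to Culf and Mastel [16]. Our third follows the strategy of Kühne and Yashfe [14], [15], who encode word problems by von Staudt's construction.

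*Notation.* Logarithms are natural. Boldface letters denote matrices. We write $H$ for entropy, $h$ for differential entropy, and $D(\cdot\|\cdot)$ for relative entropy. A random variable is *discrete* if it takes finitely many values. For a random vector, $\|X\|^2:=\mathbb E|X|^2$, and $\lfloor X\rfloor$ is taken coordinatewise. For an $n\times n$ matrix, $\tau(\mathbf A):=\frac1n\operatorname{tr}\mathbf A$, and $\|\mathbf A\|_1$ and $\|\mathbf A\|_F$ are the trace and Frobenius norms.

## II. System model

The IC with channel matrix $\mathbf H=(h_{ij})\in\mathbb R^{K\times K}$ is given by
$$Y_i=\sqrt{\mathsf{snr}}\sum_{j=1}^Kh_{ij}X_j+Z_i,\qquad i=1,\dots,K,$$
with i.i.d. standard Gaussian noise. All terminals know $\mathbf H$, receiver $i$ wants the message of transmitter $i$, and codewords have average power at most $1$. With $\overline C(\mathbf H;\mathsf{snr})$ the sum-capacity, we set
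$$\mathsf{DoF}(\mathbf H):=\limsup_{\mathsf{snr}\to\infty}\frac{\overline C(\mathbf H;\mathsf{snr})}{\frac12\log\mathsf{snr}}.\tag{1}$$

Write $L_i(X):=\sum_jh_{ij}X_j$ and $L_i'(X):=\sum_{j\ne i}h_{ij}X_j$. For a random vector $X$ in $\mathbb R^n$ and an independent standard Gaussian vector $Z$, let
$$G(X):=I(X;X+Z)=h(X+Z)-h(Z).$$
Random coding and Fano's inequality give the standard multi-letter formula [2], [6]
$$\overline C(\mathbf H;\mathsf{snr})=\sup\frac1n\sum_{i=1}^K\Big[G\big(\sqrt{\mathsf{snr}}\,L_i(X)\big)-G\big(\sqrt{\mathsf{snr}}\,L_i'(X)\big)\Big].\tag{2}$$
The supremum is over $n$ and independent $X_1,\dots,X_K$ in $\mathbb R^n$ with $\|X_j\|^2\leqslant n$. In upper bounds we may take the $X_j$ discrete and centered, since the converse only involves inputs drawn from codebooks and $G$ is translation invariant.

## III. Main results

**Theorem 1.** *There is an absolute constant $c>0$ with the following property. No algorithm, given $K$ and a $K\times K$ matrix $\mathbf H$ with positive rational entries, always outputs a number within $cK$ of $\overline C(\mathbf H;1)$.*

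*Proof.* See Section VII.

This excludes every general capacity formula that can be evaluated to a prescribed accuracy. The number of users is part of the input and $c$ is very small. The theorem therefore says nothing about $K=2$, or about approximations to within one bit per user.

For the DoF a formula does exist. Let $d(X):=\lim_{\lambda\to\infty}H(\lfloor\lambda X\rfloor)/\log\lambda$ denote information dimension.

**Theorem 2.** *For every nonzero $\mathbf H\in\mathbb R^{K\times K}$, the upper limit in (1) is a limit, and*
$$\mathsf{DoF}(\mathbf H)=\sup_X\sum_{i=1}^K\big[d(L_i(X))-d(L_i'(X))\big]=\sup_W\frac{\sum_{i=1}^K\big[H(L_i(W))-H(L_i'(W))\big]}{\max_iH(L_i(W))}.\tag{3}$$
*The first supremum is over independent real $X_j$ of finite variance for which the dimensions exist. The second is over independent discrete real $W_j$ for which the denominator is positive.*

*Proof.* See Section VIII, where we also extend the first equality to the vector ICs of [8].

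The second supremum does not change if the $W_j$ take values in $\mathbb R^n$. Indeed, some linear functional is injective on the finitely many values of the $L_i(W)$ and $L_i'(W)$, and applying it preserves all entropies.

It follows that *$\mathsf{DoF}(\mathbf H)$ depends only on which integer polynomials vanish at $\mathbf H$*. If the same polynomials vanish at $\mathbf H'$, then $h_{ij}\mapsto h'_{ij}$ extends to an isomorphism of the fields $\mathbb F,\mathbb F'$ generated by the entries. Identify the $\mathbb F$-span of the values of the $W_j$ with $\mathbb F^n$ and apply this isomorphism coordinatewise. This gives inputs for $\mathbf H'$ with the same entropies.

**Theorem 3.** *No algorithm decides, given $K$ and $\mathbf H\in\{0,1\}^{K\times K}$ with ones on the diagonal, whether $\mathsf{DoF}(\mathbf H)=K/2$. This remains true under the promise $\mathsf{DoF}(\mathbf H)\leqslant K/2$.*

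*Proof.* See Section IX.

Theorem 3 concerns the total DoF of channels with absent links. It does not address fully connected channels, or the requirement of $1/2$ DoF for each user studied in [9].

## IV. Mutual information in Gaussian noise

We use the standard facts that $0\leqslant G(X)\leqslant\frac n2\log(1+\|X\|^2/n)$, that adding an independent vector cannot decrease $G$, and that $G(X)=\frac12\log\det(\mathbf I+\mathbf Q)$ for Gaussian $X$ with covariance $\mathbf Q$. We also need the I-MMSE relation [17]
$$G(\sqrt sX)=\frac12\int_0^s\Big(\|X\|^2-\big\|\mathbb E[X\,|\,\sqrt tX+Z]\big\|^2\Big)\,dt.\tag{4}$$

**Lemma 1.** *Let $X,U$ be possibly dependent vectors in $\mathbb R^n$ with finite second moments.*

*(a) $|G(X+U)-G(X)|\leqslant\theta n+\|U\|^2/(2\theta)$ for $0<\theta\leqslant1/2$.*

*(b) $|G(X)-H(\lfloor X\rfloor)|=O(n)$, with an absolute constant.*

*(c) $|G(X+U)-G(X)|\leqslant H(U)$ if $U$ is discrete.*

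*Proof.* In (a) and (c), symmetry reduces the claim to an upper bound on $G(X+U)$.

For (a), split the noise into independent parts of variances $1-\theta$ and $\theta$. Data processing gives $G(X+U)\leqslant G(X/\sqrt{1-\theta})+G(U/\sqrt\theta)$. The second term is at most $\|U\|^2/(2\theta)$. Since $h(\lambda X+Z)\leqslant h(\lambda X+\lambda Z)$ for $\lambda\geqslant1$, the first is at most $G(X)-\frac n2\log(1-\theta)\leqslant G(X)+\theta n$.

For (b), part (a) allows us to assume that $X$ is integer-valued. Then $0\leqslant H(X)-G(X)=H(X|X+Z)\leqslant H(\lfloor Z\rfloor)$.

For (c), note that $h(X+U+Z)\leqslant h(X+Z|U)+H(U)$. ∎

By (2) and part (a), changing each entry of $\mathbf H$ by at most $\theta/K$ changes $\overline C(\mathbf H;1)$ by at most $3K\theta$.

## V. Matrix colorings

A *measurement* is a triple of positive semidefinite matrices that sum to $\mathbf I$. It is *projective* if the matrices are projections. For a finite multigraph with edge multiset $\mathcal E$, define the *defect*
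$$\inf\frac1{|\mathcal E|}\sum_{(u,v)\in\mathcal E}\ \sum_{a=1}^3\tau(\mathbf P_{u,a}\mathbf P_{v,a}).\tag{5}$$
The infimum is over all $n$ and all assignments of projective measurements $(\mathbf P_{v,a})_a$ on $\mathbb C^n$ to the vertices. For $n=1$, the quantity being minimized is the fraction of monochromatic edges in a $3$-coloring.

**Theorem 4** (Culf and Mastel [16, Sec. 8.1]; see also Harris [18]). *There are a constant $\varepsilon_0>0$ and an algorithm that maps each Turing machine to a multigraph whose defect is $0$ if the machine halts and at least $\varepsilon_0$ otherwise.*

This is the "assignment" version of entangled $3$-coloring in [16]. The rational edge weights used there are represented here by repeated edges.

In (5) we may assume that the projections are real, by identifying $\mathbb C^n$ with $\mathbb R^{2n}$. We may also assume $\tau(\mathbf P_{v,a})=1/3$, by taking the direct sum over the three cyclic shifts of the colors.

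**Theorem 5** (de la Salle [19, Thm. 1.2], specialized to matrices). *If a measurement satisfies $\sum_a\tau(\mathbf B_a^2)=1-\eta$, then there is a projective measurement on the same space with $\sum_a\tau((\mathbf B_a-\mathbf P_a)^2)\leqslant9\eta$.*

## VI. The main ideas

The channel gains commute, but the covariance matrices of the inputs in (2) need not. We let the block-length play the role of the dimension in (5).

Our channels are built from two components. A *cluster* consists of three users whose receivers observe $X_1$, $X_1+X_2$, and $X_1+X_2+X_3$ in noise. At $\mathsf{snr}=1$ their terms in (2) telescope to $G(X_1+X_2+X_3)\leqslant n\log2$. Near equality, the three covariances divided by $3$ almost form a measurement.

A *probe* is a user with a strong direct link whose transmitter disturbs nobody. If its receiver hears interference $\sqrt sT$, it loses rate $G(\sqrt sT)/n$. For Gaussian $T$ with covariance $\mathbf R$ and small $s$, the loss is about $\frac s2\tau(\mathbf R)-\frac{s^2}4\tau(\mathbf R^2)$. The quadratic term contains the products in (5).

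The difficulty is that non-Gaussian codes can cause a much smaller loss, for instance when the interference can be decoded. We rule this out in two steps, with estimates uniform in $n$. First, in a near-optimal cluster, a small amount of information about an input reveals only a small part of its energy.

Call a centered discrete vector $X$ in $\mathbb R^n$ with $\|X\|^2\leqslant n$ *$\delta$-spread* if every $U$ jointly distributed with $X$ satisfies
$$\|\mathbb E[X|U]\|^2\leqslant8\big(I(X;U)+\delta n\big).\tag{6}$$
This is a property of the law of $X$.

**Lemma 2.** *Let $X_1,X_2,X_3$ be independent, centered, and discrete, with $\|X_a\|^2\leqslant n$. Let $S$ be their sum, $\boldsymbol\Sigma$ its covariance, and $\delta:=\log2-G(S)/n$. Then each $X_a$ is $\delta$-spread, and $\|\boldsymbol\Sigma-3\mathbf I\|_1\leqslant12\sqrt\delta\,n$.*

*Proof.* Let $V=S+Z$, and let $\nu$ be the centered Gaussian law with covariance $4\mathbf I$. Direct calculation gives
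$$D(P_V\|\nu)=\delta n-(3n-\|S\|^2)/8\leqslant\delta n.$$
Since Gaussians maximize entropy, a law $P$ with mean $\mu$ and covariance eigenvalues $4x_1,\dots,4x_n$ satisfies
$$D(P\|\nu)\geqslant\frac{|\mu|^2}8+\frac12\sum_l(x_l-1-\log x_l)\geqslant\frac{|\mu|^2}8+\frac12\sum_l(\sqrt{x_l}-1)^2.\tag{7}$$
Given $(X_a,U)$, take the other two inputs and $Z$ independent of this pair. Then $\mathbb E[V|U]=\mathbb E[X_a|U]$ and
$$\mathbb E\,D(P_{V|U}\|\nu)=D(P_V\|\nu)+I(V;U)\leqslant\delta n+I(X_a;U).$$
Thus (7) gives (6).

Next apply (7) to $P_V$. Here $\sum_lx_l\leqslant n$, so $\sum_l(\sqrt{x_l}+1)^2\leqslant4n$. By Cauchy–Schwarz,
$$\|\boldsymbol\Sigma-3\mathbf I\|_1=4\sum_l|x_l-1|\leqslant4\sqrt{2\delta n\cdot4n}\leqslant12\sqrt\delta\,n.\qquad∎$$

Second, a normalized sum of many spread vectors harms a probe as much as a Gaussian does, up to and including order $s^2$. The use of conditional expectations and Hermite expansions below is borrowed from proofs of the entropic central limit theorem [20].

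**Lemma 3.** *Let $0<s\leqslant1$, and let $T=\sum_kw_kX_k$ be a finite sum of independent vectors, where $X_k$ is $\delta_k$-spread and*
$$0<w_k\leqslant N^{-1/2},\qquad\sum_kw_k^2=1,\qquad\sum_kw_k^2\delta_k\leqslant s^2.$$
*If $\mathbf Q$ is the covariance of $T$, then every real symmetric $\mathbf R$ satisfies*
$$\frac{G(\sqrt sT)}n\geqslant\frac s2\tau(\mathbf R)-\frac{s^2}4\tau(\mathbf R^2)-\frac{3s}{2n}\|\mathbf Q-\mathbf R\|_1-18s^{5/2}-\frac sN.$$

*Proof.* Fix $0<t\leqslant s$. Let $Y_k=\sqrt tX_k+Z_k$ with independent standard Gaussian $Z_k$, and put $m_k(Y_k):=\mathbb E[X_k|Y_k]$. For each value $x$ of $X_k$, expand in Hermite polynomials of $z$:
$$m_k(\sqrt tx+z)=a_k(x)+\mathbf A_k(x)z+(\text{terms of degree}\geqslant2).\tag{8}$$
Evaluated at $(X_k,Z_k)$, the three parts are orthogonal, and their squared norms sum to $\|m_k(Y_k)\|^2\leqslant n$.

*Step 1: the constant terms are small.* We drop the index $k$. Since $I(X;Y)\leqslant tn/2$, inequality (6) gives
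$$\|m(Y)\|^2\leqslant(4t+8\delta)n,\tag{9}$$
and this holds for every $t>0$. Let $Y'$ be a second observation of $X$ with fresh noise. The sum $Y+Y'$ is sufficient for $X$, so (4) and (9) yield
$$I(Y;Y')=2G(\sqrt tX)-G(\sqrt{2t}X)\leqslant\frac n2\int_0^{2t}(4r+8\delta)\,dr=(4t^2+8t\delta)n.$$
Draw $X^*$ from the posterior law of $X$ given $Y$, conditionally independently of $Y'$. Then $X^*$ has the law of $X$, we have $I(X^*;Y')\leqslant I(Y;Y')$, and $\mathbb E[X^*|Y']=\mathbb E[m(Y)|Y']$. A second application of (6) gives
$$\|\mathbb E[m(Y)|Y']\|^2\leqslant(32t^2+72\delta)n.$$
Since $a(X)=\mathbb E[m(Y)|X]$, it follows that
$$\|a(X)\|^2=\mathbb E\langle m(Y),m(Y')\rangle\leqslant n\sqrt{(4t+8\delta)(32t^2+72\delta)}.$$
Averaging with weights $w_k^2$ and using Cauchy–Schwarz, we get
$$\sum_kw_k^2\|a_k(X_k)\|^2\leqslant n\sqrt{12s\cdot104s^2}\leqslant36s^{3/2}n.\tag{10}$$

*Step 2: the mean of the linear terms.* Let $\mathbf Q_k$ be the covariance of $X_k$, and let $\mathbf M_k=\mathbf Q_k-\mathbb E[m_km_k^{\mathsf T}]$ be the error covariance of $m_k$. Then
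$$\mathbb E\mathbf A_k(X_k)=\mathbb E\big[m_k(Y_k-\sqrt tX_k)^{\mathsf T}\big]=\mathbb E[X_kY_k^{\mathsf T}]-\sqrt t\,\mathbb E[m_km_k^{\mathsf T}]=\sqrt t\,\mathbf M_k.$$
Comparison with the estimators $0$ and $Y_k/\sqrt t$ shows that $\mathbf M:=\sum_kw_k^2\mathbf M_k$ satisfies $0\preceq\mathbf M\preceq\mathbf Q$ and $\mathbf M\preceq\mathbf I/t$. Hence
$$\operatorname{tr}\mathbf M^2\leqslant\operatorname{tr}\mathbf M\mathbf Q\leqslant\tfrac12\operatorname{tr}\mathbf M^2+\tfrac12\operatorname{tr}\mathbf R^2+\|\mathbf Q-\mathbf R\|_1/t,$$
and so
$$t\operatorname{tr}\mathbf M^2\leqslant t\operatorname{tr}\mathbf R^2+2\|\mathbf Q-\mathbf R\|_1.\tag{11}$$

*Step 3: summation.* The vector $Z:=\sum_kw_kZ_k$ is standard Gaussian, and $Y:=\sum_kw_kY_k=\sqrt tT+Z$. We have $\mathbb E[T|Y]=\mathbb E[\sum_kw_km_k(Y_k)\,|\,Y]$, and $Y$ is a function of $Z$ and the $X_k$. Therefore
$$\|\mathbb E[T|Y]\|\leqslant\Big\|\sum_kw_k\,\mathbb E\big[m_k(Y_k)\,\big|\,Z,(X_l)_l\big]\Big\|.$$
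By Mehler's formula, this conditioning replaces $Z_k$ by $Z$ in (8) and multiplies the part of degree $j$ by $w_k^j$. The sum on the right thus has three orthogonal parts.

- The part of degree $0$ is $\sum_kw_ka_k(X_k)$. Its summands are independent and centered, so (10) bounds its squared norm.
- The part of degree $1$ has squared norm $\mathbb E\|\sum_kw_k^2\mathbf A_k(X_k)\|_F^2\leqslant t\operatorname{tr}\mathbf M^2+n/N$, by independence.
- The remaining part has norm at most $\sum_kw_k^3\sqrt n\leqslant\sqrt{n/N}$.

With (11), we obtain
$$\|\mathbb E[T|Y]\|^2\leqslant t\operatorname{tr}\mathbf R^2+2\|\mathbf Q-\mathbf R\|_1+36s^{3/2}n+2n/N.$$
Insert this and $\|T\|^2\geqslant\operatorname{tr}\mathbf R-\|\mathbf Q-\mathbf R\|_1$ into (4). ∎

## VII. Proof of Theorem 1

Take $\varepsilon_0\leqslant1$ rational. Fix a rational $s\in(0,1)$ with $222\sqrt s+12s\leqslant\varepsilon_0^2/88$, and an integer $N\geqslant3s^{-5}$. These are absolute constants.

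*The channel.* Take a multigraph from Theorem 4 and discard its isolated vertices. To a vertex $v$ of degree $d_v$ we assign $Nd_v$ clusters, with inputs $X_{v,k,a}$ for $1\leqslant k\leqslant Nd_v$ and $1\leqslant a\leqslant3$. To each edge $e=(u,v)$ and each ordered pair of colors $a\ne b$ we assign a probe $p=(e,a,b)$. Its receiver observes $s^{-1}X_p+\sqrt s\,T_p+Z_p$, where
$$T_p:=\frac1{\sqrt{2Nd_u}}\sum_kX_{u,k,a}+\frac1{\sqrt{2Nd_v}}\sum_kX_{v,k,b}.$$
There are no other links, and $K=6(N+1)|\mathcal E|$. Put
$$c_0:=2N\log2+3\log(1+s^{-2}+s)-3s+\tfrac{27}8s^2.$$
We shall prove that
$$\overline C(\mathbf H;1)/|\mathcal E|\geqslant c_0-12s^3\quad\text{if the defect is }0,\tag{12}$$
$$\overline C(\mathbf H;1)/|\mathcal E|\leqslant c_0-\tfrac1{44}\varepsilon_0^2s^2+222s^{5/2}\quad\text{if the defect is at least }\varepsilon_0.\tag{13}$$

Both bounds use the following identities. Given measurements $(\mathbf B_{v,a})_a$ and an edge $e=(u,v)$, set
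$$\eta_v:=1-\sum_a\tau(\mathbf B_{v,a}^2),\qquad\kappa_e:=\sum_a\tau(\mathbf B_{u,a}\mathbf B_{v,a}),\qquad\beta_e:=\eta_u+\eta_v+\kappa_e.$$
Note that $\eta_v,\kappa_e\in[0,1]$. The matrices $\mathbf R_{e,a,b}:=\frac32(\mathbf B_{u,a}+\mathbf B_{v,b})$ satisfy
$$\sum_{a\ne b}\tau(\mathbf R_{e,a,b})=6,\qquad\sum_{a\ne b}\tau(\mathbf R_{e,a,b}^2)=\tfrac92(3-\beta_e).\tag{14}$$

*Proof of (12).* Take real projective measurements $\mathbf B_{v,a}$ with $\tau(\mathbf B_{v,a})=1/3$. Let $X_{v,k,a}$ be Gaussian with covariance $3\mathbf B_{v,a}$, and let the probe inputs be standard Gaussian. The power constraints hold, and each of the $2N|\mathcal E|$ clusters contributes $\log2$ to (2).

The vector $T_p$ has covariance $\mathbf R_p\preceq3\mathbf I$ with $\tau(\mathbf R_p)=1$, so $\tau(\mathbf R_p^3)\leqslant9$. Using $\log(1+x)\leqslant x-x^2/2+x^3/3$, we see that probe $p$ contributes at least
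$$\tfrac12\log(1+s^{-2})-\tfrac12\tau\big(\log(\mathbf I+s\mathbf R_p)\big)\geqslant\tfrac12\log(1+s^{-2}+s)-\tfrac s2\tau(\mathbf R_p)+\tfrac{s^2}4\tau(\mathbf R_p^2)-2s^3.$$
Sum over the probes and apply (14). Here $\beta_e=\kappa_e$, whose average can be made arbitrarily small. This proves (12).

*Proof of (13).* Take arbitrary centered discrete inputs in (2). Let $\delta_v$ be the average, over the clusters of $v$, of the quantity $\delta$ in Lemma 2. Bounding the positive term of each probe by its received power, we find that the sum-rate is at most
$$\sum_{e\in\mathcal E}\big[2N\log2+3\log(1+s^{-2}+s)-\ell_e\big],\tag{15}$$
where, for $e=(u,v)$,
$$\ell_e:=N(\delta_u+\delta_v)+\frac1n\sum_{a\ne b}G(\sqrt s\,T_{e,a,b}).$$

We now extract measurements from the inputs. Let $\mathbf Q_{v,a}$ be the covariance of $X_{v,k,a}$ averaged over $k$, and let $\boldsymbol\Sigma_v:=\sum_a\mathbf Q_{v,a}$. By Lemma 2 and concavity, $\|\boldsymbol\Sigma_v-3\mathbf I\|_1\leqslant12\sqrt{\delta_v}\,n$. Define $\mathbf B_{v,a}$ as $\boldsymbol\Sigma_v^{-1/2}\mathbf Q_{v,a}\boldsymbol\Sigma_v^{-1/2}$ on the range of $\boldsymbol\Sigma_v$ and as $\mathbf I/3$ on its kernel. These matrices form a measurement. Omitting indices, we have
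$$\mathbf Q-3\mathbf B=(\boldsymbol\Sigma^{1/2}-\sqrt3\,\mathbf I)\,\mathbf B\boldsymbol\Sigma^{1/2}+\sqrt3\,\mathbf B\,(\boldsymbol\Sigma^{1/2}-\sqrt3\,\mathbf I).$$
Since $\|\boldsymbol\Sigma^{1/2}-\sqrt3\,\mathbf I\|_F^2\leqslant\|\boldsymbol\Sigma-3\mathbf I\|_1$ and $\operatorname{tr}\boldsymbol\Sigma\leqslant3n$, this gives
$$\|\mathbf Q_{v,a}-3\mathbf B_{v,a}\|_1\leqslant\big(12\sqrt{\delta_v}\,n\big)^{1/2}\cdot2\sqrt{3n}=12\,\delta_v^{1/4}n.\tag{16}$$

We claim that every edge satisfies
$$\ell_e\geqslant3s-\tfrac98s^2(3-\beta_e)-222s^{5/2}.\tag{17}$$
If $\delta_u+\delta_v>s^6$, then $\ell_e\geqslant Ns^6\geqslant3s$, and (17) holds because $\beta_e\leqslant3$.

Otherwise, Lemma 2 shows that Lemma 3 applies to each $T_{e,a,b}$. Its covariance is $\frac12(\mathbf Q_{u,a}+\mathbf Q_{v,b})$, which by (16) is within $12s^{3/2}n$ of $\mathbf R_{e,a,b}$ in trace norm. The three error terms in Lemma 3 then total at most $37s^{5/2}$. Summing over the six probes and using (14) gives (17).

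Finally, round the measurements to projective ones by Theorem 5. Cauchy–Schwarz gives
$$\sum_a\tau(\mathbf P_{u,a}\mathbf P_{v,a})\leqslant\kappa_e+3\sqrt{\eta_u}+3\sqrt{\eta_v}\leqslant7\sqrt{\beta_e}.$$
If the defect is at least $\varepsilon_0$, the average of $\beta_e$ is therefore at least $\varepsilon_0^2/49$. Since $9/(8\cdot49)>1/44$, (15) and (17) give (13).

*Conclusion.* By the choice of $s$, the two bounds on $\overline C(\mathbf H;1)$ differ by at least $\varepsilon_0^2s^2|\mathcal E|/88=5cK$, where
$$c:=\frac{\varepsilon_0^2s^2}{2640(N+1)}.$$
By the remark after Lemma 1, we can compute a matrix with positive rational entries whose sum-capacity is within $cK$ of that of $\mathbf H$. An algorithm as in Theorem 1 would then determine $\overline C(\mathbf H;1)$ to within $2cK$. It would distinguish (12) from (13), and thus solve the halting problem. ∎

## VIII. Proof of Theorem 2

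The converse in [6] uses Diophantine estimates to keep linear combinations of quantized inputs apart. We instead adapt the quantizer to the channel.

**Lemma 4.** *Let $h_1,\dots,h_m\in\mathbb R$ and $\varepsilon>0$. For all large $\lambda$ there is a set $\Lambda$, consisting of one point from each interval $[z,z+1)$ with $z=0,\dots,\lfloor\lambda\rfloor$, such that*
$$\Lambda^*:=\Big\{\sum_lh_lx_l:\ x_l\in\Lambda\cup\{0\}\Big\}$$
*has at most $\lambda^\varepsilon$ points in any interval of length $1$.*

*Proof.* Implied constants do not depend on $\lambda$. Let $\mathcal B_d$ be the set of values at $(h_1,\dots,h_m)$ of the integer polynomials of degree at most $d$ whose coefficients have absolute sum at most $(m+1)^d$. Then $0,1\in\mathcal B_d$, and
$$\mathcal B_d+\sum_lh_l\mathcal B_d\subseteq\mathcal B_{d+1}.$$
As $\log|\mathcal B_d|$ grows at most polynomially, there is a $d$ with $|\mathcal B_{d+1}|\leqslant|\mathcal B_d|^{1+\varepsilon/2}$. (This step is taken from [9, Lem. 1].) Put $\mathcal B:=\mathcal B_d$, and let $\rho$ be its minimum distance.

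Let $\ell$ be the least integer with $|\mathcal B|^\ell\geqslant\lambda$, and draw $\theta$ uniformly from $[0,\lambda]^\ell$. Join distinct $b,b'\in\mathcal B^\ell$ by an edge if $|\langle\theta,b-b'\rangle|\leqslant1$. Each edge has probability at most $2/(\rho\lambda)$, so for some $\theta$ the average degree is at most $2|\mathcal B|/\rho$. By Turán's theorem, $\langle\theta,\mathcal B^\ell\rangle$ then contains a set $\Lambda_1$ of $\Omega(\lambda)$ points at mutual distances greater than $1$.

Define $\Lambda_1^*$ in the same way as $\Lambda^*$. The set $\Lambda_1^*+\Lambda_1$ lies in $\langle\theta,\mathcal B_{d+1}^\ell\rangle$, which has $O(\lambda^{1+\varepsilon/2})$ elements. As $x$ ranges over the points of $\Lambda_1^*$ in an interval of length $1$ and $y$ ranges over $\Lambda_1$, the sums $x+y$ are distinct. Each such interval therefore contains $O(\lambda^{\varepsilon/2})$ points of $\Lambda_1^*$.

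We have $\Lambda_1\subseteq[-R,R]$ for an integer $R$ with $\lambda\leqslant R=O(\lambda\log\lambda)$. A translate of $\Lambda_1$ by a uniformly random integer in $[-2R,2R]$ meets each given $[z,z+1)$ with probability $\Omega(1/\log\lambda)$. By the union bound, some $O(\log^2\lambda)$ translates together meet all these intervals. Choose $\Lambda$ from their union. Then $\Lambda^*$ is covered by $O(\log^{2m}\lambda)$ translates of $\Lambda_1^*$, and the lemma follows. ∎

Let $\Delta_1$ and $\Delta_2$ be the two suprema in (3), and put $\lambda:=\sqrt{\mathsf{snr}}$. Note that $\Delta_2\leqslant K$.

*Lower bound.* This direction is known [6], [7]. Formula (2) with $n=1$ and Lemma 1(b) give $\liminf\overline C/\log\lambda\geqslant\Delta_1$.

By Hochman's theorem [21], in the form [5, Thm. 2], if the $U_k$ are i.i.d. copies of a discrete real $U$, then $\sum_kr^kU_k$ has information dimension $\min\{H(U)/\log(1/r),1\}$ for all $r\in(0,1)$ outside a set of Hausdorff dimension $0$. Given $W_1,\dots,W_K$, use the inputs $X_j=\sum_kr^kW_{j,k}$ formed from independent copies. Let $\log(1/r)$ decrease to $\max_iH(L_i(W))$ while avoiding the $2K$ exceptional sets. This gives $\Delta_1\geqslant\Delta_2$.

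*Upper bound.* Fix $\varepsilon>0$ and apply Lemma 4 to the list of all entries of $\mathbf H$. Given discrete inputs $X_j$ in (2), form $W_j$ by replacing each coordinate of $\lambda(X_j-\lfloor X_j\rfloor)$ with the point of $\Lambda$ that has the same integer part. The $W_j$ are independent.

Let $L$ be one of the forms $L_i,L_i'$. By Lemma 1(b), $H(\lfloor X_j\rfloor)=O(n)$. Parts (c), (a), and (b) of that lemma, applied in this order, show that
$$G(\lambda L(X)),\qquad G\big(\lambda L(X-\lfloor X\rfloor)\big),\qquad G(L(W)),\qquad H(\lfloor L(W)\rfloor)$$
differ by $O(n)$, with constants depending only on $\mathbf H$. Every coordinate of $L(W)$ lies in $\Lambda^*$, so its integer part leaves at most $\lambda^\varepsilon$ possibilities for it. Hence
$$\big|G(\lambda L(X))-H(L(W))\big|\leqslant n\big(\varepsilon\log\lambda+O(1)\big).\tag{18}$$
Moreover, $H(L_i(W))\leqslant n\log|\Lambda^*|\leqslant n((1+\varepsilon)\log\lambda+O(1))$. Since vector-valued $W_j$ are allowed in $\Delta_2$, we obtain
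$$\overline C(\mathbf H;\mathsf{snr})\leqslant\big((1+\varepsilon)\Delta_2+2K\varepsilon\big)\log\lambda+O(1).$$
As $\varepsilon$ is arbitrary, $\limsup\overline C/\log\lambda\leqslant\Delta_2$. ∎

**Remark 1** (vector ICs). Suppose that the $h_{ij}$ are $M\times M$ matrices, as in [8]. Formula (2), the lower bound by $\Delta_1$, and the proof of (18) carry over, with an additional factor $M$ on the right of (18).

Choose $b$ with $\lambda\leqslant b=O(\lambda)$ and $\Lambda^*\subseteq[-b,b]$, and set $r:=1/(8b)$. Concatenate i.i.d. copies of the block $W_j$ into a sequence of letters $W_j^{(k)}\in\mathbb R^M$, and put $\widetilde X_j:=\sum_{k\geqslant1}r^kW_j^{(k)}$. Then $L(\widetilde X)$ is self-similar, so its information dimension exists [22].

The digits of $L(\widetilde X)$ after the $k$-th contribute at most $r^k/4$ to each coordinate. Thus the first $k$ digits determine $\lfloor4r^{-k}L(\widetilde X)\rfloor$ up to $O(1)$ possibilities. Conversely, this vector and the preceding digits confine each coordinate of each of the first $k$ digits to an interval of length $1$. It follows that $d(L(\widetilde X))\log(1/r)$ is within $M\varepsilon\log\lambda$ of $H(L(W))/n$. Since $\log(1/r)=\log\lambda+O(1)$, (18) gives $\mathsf{DoF}(\mathbf H)\leqslant\Delta_1+O(\varepsilon)$. The first equality in (3) therefore holds for all vector ICs.

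## IX. Proof of Theorem 3

A *configuration* consists of a finite set $\mathcal P$ of labels, a list of frames, and a list of incidences. A *frame* is a triple of distinct labels, and every label belongs to some frame. An *incidence* is an expression $p\subseteq q+r$, where $q,r$ belong to a common frame.

A *model* is a nonzero abelian group $\mathcal M$ with subgroups $\mathcal M_p$ such that every frame gives a direct sum decomposition of $\mathcal M$ and every incidence holds.

An *approximate linear model* is a sequence of families of subspaces $\mathcal V_p\subseteq\mathbb R^n$, with $n\to\infty$, such that:

- for every frame, both the sum of the three dimensions and the dimension of the sum are $n+o(n)$;
- for every incidence, $\dim(\mathcal V_p+\mathcal V_q+\mathcal V_r)\leqslant\dim\mathcal V_q+\dim\mathcal V_r+o(n)$.

**Lemma 5.** *From a configuration one can compute a $0/1$ channel matrix with unit diagonal and $\mathsf{DoF}(\mathbf H)\leqslant K/2$. Equality holds if there is an approximate linear model, and equality implies that there is a model.*

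*Proof. The channel.* A *test* is a list of subsets of $\mathcal P$ that together cover a designated frame. We use:

- the test $\{p\},\{q\},\{r\}$ for each frame $(p,q,r)$;
- the test $\{p,q,r\},\{x\}$ for each incidence $p\subseteq q+r$, where $(q,r,x)$ is a frame;
- one test consisting of $\mathcal P$ alone.

Let $n_t$ be the number of tests. Give each frame $n_t+1$ clusters, whose three users carry the three labels of the frame. For $\mathcal J\subseteq\mathcal P$, let $T_{\mathcal J}$ be the sum of all cluster inputs with labels in $\mathcal J$. For each set $\mathcal J$ in each test, add a probe whose receiver observes its own input plus $T_{\mathcal J}$.

With $n_c$ clusters and $n_p$ probes, put $d_0:=n_c+n_p-n_t$. We prove the lemma with $d_0$ in place of $K/2$. This suffices: $K-2d_0=n_c-n_p+2n_t>0$, and adding $K-2d_0$ isolated users, each with one DoF, moves the threshold to half the number of users.

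*Achievability.* Given an approximate linear model, let users with label $p$ send standard Gaussians on $\mathcal V_p$, and let probes send standard Gaussians on $\mathbb R^n$. In (2), each cluster obtains $1-o(1)$ DoF, and the probe for $\mathcal J$ obtains $1-\frac1n\dim\sum_{p\in\mathcal J}\mathcal V_p$. The total is at least $d_0-o(1)$.

*Upper bound.* Take discrete inputs in (3), and let $D$ be the denominator. A cluster whose inputs sum to $S$ contributes $H(S)\leqslant D$ to the numerator. A probe contributes at most $D-H(T_{\mathcal J})$.

Let $D-\delta_f$ be the average of $H(S)$ over the clusters of frame $f$. For a test $t$ with frame $f$, subadditivity and independence give $\sum_{\mathcal J\in t}H(T_{\mathcal J})\geqslant H(S)$ for each of these clusters. Write this sum as $D-\delta_f+\sigma_t$, so that $\delta_f,\sigma_t\geqslant0$. Since each frame has $n_t+1$ clusters, the numerator is at most
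$$d_0D-\sum_f\delta_f-\sum_t\sigma_t.$$
By Theorem 2, $\mathsf{DoF}(\mathbf H)\leqslant d_0$.

*The case of equality.* If equality holds, there is a sequence of inputs along which all $\delta_f$ and $\sigma_t$ are $o(D)$. Passing to vectors of i.i.d. copies, we may assume $D\to\infty$. We write $\approx$ for equality up to $o(D)$. Every cluster and every test satisfies
$$H(S)\approx D\approx\sum_{\mathcal J\in t}H(T_{\mathcal J}).\tag{19}$$
Compare a cluster with the test of its frame. The sum of the entropies of its three inputs lies between the two outer terms of (19). Hence $H(W)\approx H(T_{\{p\}})$ for every cluster input $W$ with label $p$.

Now consider the abelian group of all sequences of discrete random vectors, defined on $[0,1]$ with Lebesgue measure and of the same dimensions as the inputs. Any finitely supported joint law extending that of a given variable can be realized on this space. Let $\mathcal N$ be the subgroup of sequences with $H(X)\approx0$. With primes denoting independent copies, define
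$$\partial_U(X):=H(X+U')-H(U)=I(X;X+U'),\qquad[U]:=\{X:\partial_U(X)\approx0\}.$$
Call $U$ *stable* if $U\in[U]$. For independent $U,V$, data processing gives
$$\partial_{U+V}(X)\leqslant\partial_U(X),\qquad\partial_T(U+V)\leqslant\partial_T(U)+\partial_T(V).\tag{20}$$
In particular, independent sums of stable variables are stable. Each summand $W$ of $T_{\mathcal J}$ has a fellow summand $\widetilde W$ with the same label $p$, and $\partial_{\widetilde W}(W)\leqslant H(T_{\{p\}})-H(\widetilde W)\approx0$. By (20), every $T_{\mathcal J}$ is stable.

We also use Ruzsa's triangle inequality [23]: for independent $X,Y,Z$,
$$H(X-Y)+H(Z)\leqslant H(X+Z)+H(Y+Z).\tag{21}$$
The following four facts hold for independent stable $U,V$.

(i) *$[U]$ is a group containing $\mathcal N$.* It contains $\mathcal N$ because $\partial_U(X)\leqslant H(X)$. By (21), $\partial_U(-X)\leqslant\partial_U(X)+\partial_U(U)$. For possibly dependent $X,Y$,
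$$\partial_U(X+Y)\leqslant\partial_U(U)+I(X+Y;X+Y+U'+U'')\leqslant\partial_U(U)+\partial_U(X)+\partial_U(Y).$$

(ii) *If $H(U+V)\approx H(U)$, then $[U+V]=[U]$.* Use (20) and $\partial_U(X)\leqslant\partial_{U+V}(X)+H(U+V)-H(U)$.

(iii) *If $H(U+V)\approx H(U)+H(V)$, then $[U]\cap[V]=\mathcal N$.* For $X$ in the intersection, (21) and (i) give
$$H(U+V)+H(X)\leqslant H(X+U')+H(X-V')\approx H(U)+H(V).$$

(iv) *$[U+V]=[U]+[V]$.* The inclusion $\supseteq$ follows from (20) and (i). Conversely, let $X\in[U+V]$. Let $(X^*,U^*,V^*)$ be a conditionally independent copy of $(X,U',V')$ given $X+U'+V'$. Then $I(X;X^*)\approx0$ and
$$X=X^*+(U^*-U')+(V^*-V'),$$
where the two brackets lie in $[U]$ and $[V]$ by (i).

The strong functional representation lemma [24] provides $R$, independent of $X$, with
$$H(X^*|R)\leqslant I(X;X^*)+\log\big(I(X;X^*)+1\big)+O(1)\approx0.$$
Conditioning on $R$ leaves the law of $X$ unchanged. By concavity of entropy, it does not increase $\partial_U(U^*-U')$ or $\partial_V(V^*-V')$ on average. Since these quantities are nonnegative, some value of $R$ makes both of them, and the entropy of $X^*$, equal to $o(D)$. Realizing this conditional joint law with the given $X$ shows that $X\in\mathcal N+[U]+[V]=[U]+[V]$.

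Finally, put $\mathcal M:=[T_{\mathcal P}]/\mathcal N$ and $\mathcal M_p:=[T_{\{p\}}]/\mathcal N$. For every frame $f$, (19) gives
$$H(T_{\mathcal P})\approx H(T_f)\approx\sum_{p\in f}H(T_{\{p\}})\approx D.$$
Hence $\mathcal M\neq0$, and (ii)–(iv) show that $\mathcal M=\bigoplus_{p\in f}\mathcal M_p$. For an incidence, comparing its test with that of its frame gives $H(T_{\{p,q,r\}})\approx H(T_{\{q,r\}})$. By (ii) and (iv), $\mathcal M_p\subseteq\mathcal M_q+\mathcal M_r$. We have constructed a model. ∎

It remains to encode a word problem. Kharlampovich [25] constructed a finitely presented solvable group $\Pi$ whose word problem is undecidable. Given a word $w$ in its generators, adjoin a free generator $t$. By naming subwords, compute a finite presentation of $\Pi*\langle t\rangle$ in which all relations have the form $gh=k$. We include a generator $e$ with relations $eg=g$ and $ge=g$ for all generators $g$, and a separate generator $z$ representing $wtw^{-1}t^{-1}$.

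Take labels $E_1,E_2,E_3$, and labels $A_g,B_g,C_g$ for each generator $g$. The frames are $(E_1,E_2,E_3)$, $(A_e,A_z,E_3)$, and, for all $g,h$,
$$(A_g,E_2,E_3),\ (E_1,A_g,E_3),\ (E_1,B_g,E_3),\ (E_1,E_2,B_g),\ (C_g,E_2,E_3),\ (A_h,B_g,E_3).$$
The incidences are
$$A_g\subseteq E_1+E_2,\qquad B_g\subseteq E_2+E_3,\qquad C_g\subseteq E_1+E_3,$$
together with $C_k\subseteq A_h+B_g$ for each relation $gh=k$.

*If $w=1$ in $\Pi$, there is no model.* In a model, identifying labels with subgroups, we would have
$$A_g=\{x-\alpha_gx:x\in E_1\},\quad B_g=\{y-\beta_gy:y\in E_2\},\quad C_g=\{x-\gamma_gx:x\in E_1\},$$
with isomorphisms $\alpha_g:E_1\to E_2$ and $\beta_g:E_2\to E_3$, and homomorphisms $\gamma_g:E_1\to E_3$. Each relation $gh=k$ forces $\gamma_k=\beta_g\alpha_h$. In particular, $\gamma_g=\beta_e\alpha_g=\beta_g\alpha_e$. The automorphisms $\alpha_e^{-1}\alpha_g$ therefore satisfy all the relations.

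Since $z$ represents the identity, $A_z=A_e$. The frame $(A_e,A_z,E_3)$ then forces $A_e=0$. Hence $E_1=E_2=E_3=0$, contradicting $\mathcal M\ne0$.

*If $w\ne1$ in $\Pi$, there is an approximate linear model.* Map $\Pi*\langle t\rangle$ to the wreath product $\mathbb Z[\Pi]\rtimes\Pi$ by sending $t$ to $1\in\mathbb Z[\Pi]$. Then $z$ maps to $w-1\in\mathbb Z[\Pi]$, which has infinite order. The wreath product is infinite and solvable, so it has Følner sets $\mathcal F$ of sizes $n\to\infty$.

Let $\pi_g$ be a permutation of $\mathcal F$ that agrees with left multiplication by $g$ whenever the product lies in $\mathcal F$. For each relation, $\pi_g\pi_h$ and $\pi_k$ agree outside $o(n)$ points. Every cycle of $\pi_z$ contains a point $x$ with $zx\notin\mathcal F$. Thus $\pi_z$ has $o(n)$ cycles, and the matrix $\pi_z-\pi_e$ has rank $n-o(n)$.

Let $E_1,E_2,E_3$ be the three summands of $(\mathbb R^{\mathcal F})^3$, and define $A_g,B_g,C_g$ as above with $\alpha_g=\beta_g=\gamma_g=\pi_g$. All these subspaces have dimension $n$. The frame $(A_e,A_z,E_3)$ spans dimension $2n+\operatorname{rank}(\pi_z-\pi_e)=3n-o(n)$. For a relation $gh=k$,
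$$\dim(C_k+A_h+B_g)=2n+\operatorname{rank}(\pi_k-\pi_g\pi_h)=2n+o(n).$$
All other frames and incidences hold exactly.

By Lemma 5, the resulting channel has $K/2$ DoF if and only if $w\ne1$ in $\Pi$. This is undecidable. ∎
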